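\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{model}[theorem]{Model}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\sbits}{\{\pm1\}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\SBM}{\mathsf{SBM}}
\newcommand{\Hb}{\mathsf h}
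\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\normf}[1]{\lVert #1\rVert_{\mathrm F}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\title{Private community detection at the Kesten--Stigum threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that differential privacy does not move the threshold for community detection. In the stochastic block model with average degree $d$ and bias $\gamma$, for every $\eps>0$, we give a polynomial-time algorithm that satisfies pure $\eps$-differential \emph{node} privacy and achieves weak recovery whenever $\gamma^2d>1$. Earlier efficient algorithms did not reach this threshold even under approximate edge privacy. The result extends to any fixed number of communities.

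We also determine the price of privacy above the threshold. The optimal misclassification rate is $\frac12\exp(-\Theta(\min\{\gamma^2d,\eps\}))$ under node privacy and $\frac12\exp(-\Theta(\min\{\gamma^2d,\eps\gamma d\}))$ under edge privacy. Both rates are attained in worst-case polynomial time, from constant degree to degree $n^{1-\Omega(1)}$.

The algorithms come from a general mechanism that releases a vector correlated with the outlier eigenvectors of a matrix. It also gives pure private estimation of a two-component Gaussian mixture down to the spectral threshold.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Many estimation problems in high dimensions have a sharp threshold. Below a critical signal strength no efficient algorithm is known to beat a random guess, and above it a spectral algorithm does. When the data describe people, we also want the output to be differentially private \cite{DMNS06}. This paper asks whether that requirement moves the threshold.

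\paragraph{Stochastic block model.}
The best understood threshold of this kind belongs to community detection; see \cite{Abb18} for background.

\begin{model}[Stochastic block model]\label{model:sbm}
Let $x\in\sbits^n$, $d>0$ and $\gamma\in(0,1]$. In the graph $\mathbf G\sim\SBM_n(d,\gamma,x)$, each pair $\{i,j\}$ is an edge independently with probability $(1+\gamma x_ix_j)d/n$. We call $x$ \emph{balanced} if $|\sum_ix_i|\le n^{2/3}$. The parameters $n,d,\gamma$ are public.
\end{model}

The \emph{overlap} of an estimate $\hat x\in\sbits^n$ is $|\ip{\hat x,x}|/n$, and its misclassification rate is $\err(\hat x,x)=\frac12(1-|\ip{\hat x,x}|/n)$. \emph{Weak recovery} means that the overlap is bounded away from zero with high probability. For fixed $d$ and $\gamma$, it is possible in polynomial time if $\gamma^2d>1$ \cite{Mas14,MNS18,BLM18} and impossible otherwise \cite{MNS15}. This is the Kesten--Stigum (KS) threshold.

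\paragraph{Private community detection.}
Under \emph{edge privacy}, two graphs on $[n]$ are adjacent if they differ in one edge. Under the stronger \emph{node privacy}, they are adjacent if they differ only in edges at one vertex.

Edge-private exact recovery, which needs logarithmic degree, is studied in \cite{SNVT22,CCd23,NV24,CEK26}. Our starting point is the work of Chen, Cohen-Addad, d'Orsi, Epasto, Imola, Steurer and Tiegel \cite{CCd23}, which also treats weak recovery. Their efficient $(\eps,\delta)$-edge-private algorithm needs $\gamma\sqrt d\ge12800$ and $\eps^2\gamma d\gtrsim\log(1/\delta)$. For constant $\eps$ and $\delta=n^{-\Omega(1)}$ this again forces logarithmic degree. Their pure edge-private algorithm works at constant degree, but it takes exponential time and needs both $\gamma^2d$ and $\eps\gamma d$ to be large. They prove a lower bound for pure privacy and ask for matching bounds under approximate privacy.

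Under node privacy, the model parameters can be estimated efficiently \cite{CDd24}. For the labels, Klopp and Zadik \cite{KZ26} give an exponential-time algorithm. Marchis, D'souza, Fl\'idr and Loh \cite{MDFL26} give efficient algorithms for consistent recovery, a goal that requires $\eps\to\infty$. Marchis, Klopp, Loh and Zadik \cite{MKLZ26} achieve exact recovery for $d=\Omega(\log n)$ and $\eps=\Theta(\log n)$, in time that is polynomial with high probability. To our knowledge, no efficient algorithm was known to reach the KS threshold with constant $\eps$ and $\delta\le 1/n$, under either notion of privacy.

\paragraph{Robustness at the threshold.}
The KS threshold is known to survive adversarial changes to a small fraction of the edges or vertices \cite{DdNS21,DdHS23,MRW24,HHM26}. Robust estimators can often be made private \cite{CCd23,HKMN23}, but the transformations rely on the estimate being \emph{close} to the truth. Near the threshold even the best estimate is almost orthogonal to the truth. We therefore need a different route to privacy.

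\subsection{Results}\label{sec:results}

To treat both notions of privacy together, we define the \emph{effective budget}
\[
\eps_*:=\begin{cases}\eps&\text{for node privacy,}\\ \eps\gamma d&\text{for edge privacy.}\end{cases}
\]
The parameters $d,\gamma,\eps$ may depend on $n$. All running times hold for every input.

\paragraph{Weak recovery.}
Our main result is that the threshold stays in place for every privacy budget.

\begin{theorem}[Private weak recovery at the KS threshold]\label{thm:weak}
For every $\kappa\in(0,1)$ there are $c,C>0$ such that the following holds for both node and edge privacy. Let $\gamma^2d\ge1+\kappa$, $d\le n^{1-\kappa}$ and $\eps>0$. There is an $\eps$-differentially private algorithm, running in time $n^{O_\kappa(1)}$, that for every balanced $x$, on input $\mathbf G\sim\SBM_n(d,\gamma,x)$, returns $\hat x\in\sbits^n$ with
\[
\tfrac1n|\ip{\hat x,x}|\ge c\cdot\min\{1,\eps_*\}
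\]
with probability at least $1-o(1)-C\exp(-c\eps_*^2n)$.
\end{theorem}

The constant $c$ does not depend on the degree. Node privacy is thus much cheaper than group privacy over $d$ edges would suggest. The theorem also extends to the general sparse model.

\begin{model}[General sparse block model]\label{model:general}
Fix a probability vector $\pi\in(0,1)^k$ and a symmetric nonnegative matrix $P\in\R^{k\times k}$. We assume that $P\diag(\pi)$ has all row sums equal to $d$, and that some power of it has positive entries. Its eigenvalues are $d=\mu_1>|\mu_2|\ge\dots\ge|\mu_k|$. The labels $x\in[k]^n$ have proportions $\pi+O(n^{-1/3})$, and each pair $\{i,j\}$ is an edge independently with probability $P_{x_ix_j}/n$.
\end{model}

\begin{theorem}[Any number of communities]\label{thm:general}
In Model~\ref{model:general}, suppose the KS condition $\mu_2^2>d$ holds. There is $c=c(\pi,P)>0$ such that, for every fixed $\eps>0$, a polynomial-time $\eps$-node-private algorithm returns a set of vertices with the following property. With high probability, the fractions of some two communities that lie in the set differ by at least $c\cdot\min\{1,\eps\}$.
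\end{theorem}

This is the usual notion of weak recovery for general block models \cite{Abb18}. The KS condition is widely conjectured to be necessary for polynomial-time algorithms even without privacy.

\paragraph{The optimal error rate.}
Theorem~\ref{thm:weak} can be amplified to a rate that interpolates between a random guess and exact recovery. Let
\[
\Lambda:=\min\{\gamma^2d,\ \eps_*\}.
\]

\begin{theorem}[Private recovery at the optimal rate]\label{thm:rate}
Under the assumptions of Theorem~\ref{thm:weak}, for large $n$, there is an $\eps$-differentially private algorithm, running in time $n^{O_\kappa(1)}$, such that for every balanced $x$
\[
\E\err(\hat x,x)\le\tfrac12\exp(-c\Lambda)+O(n^{-2}),\qquad c=c(\kappa)>0.
\]
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
There is an absolute constant $C$ such that the following holds for large $n$ and both notions of privacy. Let $\gamma^2d\ge1$, $d\le n/4$, $n^{-1/2}\le\Lambda\le\frac1{24}\log n$ and $\delta\le n^{-3}$. For every $(\eps,\delta)$-differentially private algorithm there is a balanced $x$ with
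\[
\E\err(\hat x,x)\ge\tfrac12\exp(-C\Lambda).
\]
\end{theorem}

For small $\eps_*$, Theorem~\ref{thm:lower} shows that the overlap in Theorem~\ref{thm:weak} is optimal up to a constant factor. For edge privacy, Theorem~\ref{thm:rate} attains in polynomial time the rate of the exponential-time algorithm of \cite{CCd23}, and Theorem~\ref{thm:lower} shows that approximate privacy does not improve it. This answers their question for the expected error, up to constants in the exponent. For node privacy, a constant budget $O(\log(1/\zeta))$ suffices for any constant error $\zeta$ once $\gamma^2d\gtrsim\log(1/\zeta)$. Exact recovery follows when $\Lambda\gtrsim\log n$. Related lower bounds appear in \cite{CCd23,KZ26,MDFL26,MKLZ26}.

We do not determine the constants in the exponent, and the degree of the polynomial running time grows as $\kappa\to0$.

\paragraph{Mixtures of Gaussians.}
The mechanism is not specific to graphs. In the next result, datasets are adjacent if they differ in one sample.

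\begin{theorem}[Private estimation at the spectral threshold]\label{thm:gmm}
Let $x\in\sbits^n$ and let $\mathbf y_i\sim N(x_i\mu,I_p)$, $i\in[n]$, be independent. Suppose $p/n\to a\in(0,\infty)$, and $\norm\mu=\lambda$ is a public constant with $\lambda^4>a$. There is $c=c(a,\lambda)>0$ such that, for every fixed $\eps>0$, a polynomial-time $\eps$-differentially private algorithm returns $\hat x\in\sbits^n$ and a unit vector $\hat\mu$ satisfying, with high probability,
\[
\tfrac1n|\ip{\hat x,x}|\ge c\cdot\min\{1,\eps\}\qquad\text{and}\qquad|\ip{\hat\mu,\mu}|\ge c\cdot\min\{1,\eps\}.
\]
\end{theorem}

\section{Techniques}\label{sec:techniques}

Above the threshold, each of our problems comes with a symmetric matrix $M_0$ that has only a few negative eigenvalues. Every $u\in[-1,1]^n$ for which $u^\top M_0u$ is substantially negative correlates with the signal. The task is to release such a correlation privately.

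\paragraph{Sampling from the conjugate.}
Suppose $\Psi_Y(u)$ is a low-sensitivity version of $u^\top M_0u$. The exponential mechanism \cite{MT07} samples $u$ with density proportional to $e^{-\tau\Psi_Y(u)}$, where $\tau\approx\eps$. For small $\tau$ one expects entropy to win and the sample to be uninformative. Yun and Dudeja \cite{YD25} establish such a phase transition for private PCA.

We instead use the convex conjugate $h_Y(z)=\max_u\{\sigma\ip{z,u}-\Psi_Y(u)\}$ as the score, and sample $z$ with density proportional to
\[
\exp\big(-\norm z^2/2+\tau h_Y(z)\big).
\]
Conjugation preserves sensitivity, so this is equally private. The gradient of $h_Y$ is $\sigma$ times a near-minimizer of $\Psi_Y$, however small $\tau$ is. The Gaussian is therefore pushed toward the signal, and the correlation decays only linearly in $\tau$.

\paragraph{Making the density tractable.}
This density is not log-concave, since it has modes for both $x$ and $-x$. For a worst-case graph, even $h_Y$ could be hard to evaluate. We therefore define $\Psi_Y(u)$ as a maximum of $u^\top Mu$ over surrogate matrices $M$. A surrogate pays for its distance to the data, and for the squared Frobenius norm of a matrix $L$ with $M+L\succeq0$.

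The key observation is that the optimal $L$ hardly depends on $u$. This is the stability principle for strongly convex programs from \cite{CCd23}, with $u$ in the role of the dataset. All the nonconvexity of $\Psi_Y$ is then confined to one subspace of constant dimension. A grid on that subspace splits the density into polynomially many log-concave pieces. Koehler, Lee and Risteski \cite{KLR22} used a grid over outlier directions in a similar way to sample from Ising models.

\paragraph{Node privacy.}
For node privacy, the distance to the data is a semidefinite relaxation of the number of vertices that must be rewired. This follows the idea of the sum-of-squares exponential mechanism \cite{HKM22,HKMN23,CDd24}. Our relaxation needs only a bound on the spectral norm, which is why the constants do not depend on the degree.

\paragraph{Comparison with work on the Bethe Hessian.}
At constant degree, $M_0$ is the Bethe Hessian of \cite{SKZ14}. Mohanty, Raghavendra and Wu \cite{MRW24} used it for robust recovery, counting its negative eigenvalues with the Ihara--Bass formula and building test vectors from nonbacktracking walks. See also \cite{SZ25,DM26,HHM26}. Section~\ref{sec:sparse} follows this approach. We prove the exact spectral statements we need, but do not regard them as a main contribution.

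\section{Preliminaries}\label{sec:prelim}

We write $\norm\cdot$ for the Euclidean and spectral norms, $\norm\cdot_1$ for the entrywise $\ell_1$-norm, $\circ$ for the entrywise product, and $J$ for the all-ones matrix. Let
\[
\cQ:=[-1,1]^n,\qquad q_M(u):=\tfrac1nu^\top Mu,\qquad \clip_T(y):=\max\{-T,\min\{y,T\}\}.
\]
For $S\subseteq[n]$, the matrix $Y^S$ is $Y$ with the rows and columns in $S$ set to zero, and similarly for vectors. The adjacency and degree matrices of a graph are $A$ and $D$. We abbreviate ``with probability $1-o(1)$'' to w.h.p.

As in \cite{CCd23}, we count arithmetic operations and do not track bit complexity. In particular we treat convex programs as solved exactly. Ours are semidefinite programs of polynomial size, or concave maximizations over $\cQ$ of functions evaluated by such programs.

\subsection{Differential privacy and sampling}

An algorithm $\mathcal M$ is \emph{$(\eps,\delta)$-differentially private} (DP) if $\Pr[\mathcal M(Y)\in E]\le e^\eps\Pr[\mathcal M(Y')\in E]+\delta$ for all adjacent $Y,Y'$ and all events $E$. It is $\eps$-DP if this holds with $\delta=0$. We use composition and post-processing freely.

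\begin{fact}[Log-concave sampling and integration \cite{AK91,LV06}]\label{fact:logconcave}
Let $f$ be a function on a ball of radius $n^{O(1)}$ in $\R^n$, given by an evaluation oracle, with $\log f$ concave and $n^{O(1)}$-Lipschitz. In time $\mathrm{poly}(n,1/\eta,\log(1/\xi))$, one can sample from the density proportional to $f$ up to total variation distance $\xi$, and estimate $\int f$ within a factor $e^{\pm\eta}$ with probability $1-\xi$.
\end{fact}

\subsection{Random graphs}

By the Efron--Stein inequality, a function of $\mathbf G\sim\SBM_n(d,\gamma,x)$ that changes by at most $b$ when one edge is flipped has variance at most $b^2nd$.

The \emph{nonbacktracking matrix} of a symmetric matrix $X$ has entries $\mathsf B_{(i,j),(k,l)}=X_{kl}1_{j=k}1_{i\ne l}$. For a graph we take $X=A$ and restrict to directed edges. The Ihara--Bass formula states that
\begin{equation}\label{eq:ihara}
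\det(I-t\mathsf B)=(1-t^2)^{|E|-n}\det H(t),\qquad H(t):=I-tA+t^2(D-I).
\end{equation}

\begin{fact}[{\cite[Theorem 4]{BLM18}}]\label{fact:blm}
In Model~\ref{model:general} with $d>1$, w.h.p.\ $\mathsf B$ has one eigenvalue $\mu_j+o(1)$ for each $j$ with $\mu_j^2>d$. All its other eigenvalues have modulus at most $\sqrt d+o(1)$.
\end{fact}

\begin{fact}[{Local convergence, see \cite[Chapter 3]{Hof24}}]\label{fact:local}
Consider the random tree whose root $o$ has label drawn from $\pi$, and in which a vertex with label $a$ has independently $\mathrm{Poisson}(P_{ab}\pi_b)$ children with label $b$. Let $\varphi$ be a function of the labeled neighborhood of a fixed radius, bounded by a polynomial in the size of that neighborhood. In Model~\ref{model:general}, $\frac1n\sum_i\varphi(i)\to\E\varphi(o)$ in probability.
\end{fact}

The usual statement is for bounded $\varphi$. It extends because neighborhood sizes have bounded moments of all orders.

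\begin{fact}[{\cite[Theorem 2.5 and Lemma 4.1]{BBK20}}]\label{fact:bbk}
Let $X$ be a real symmetric $n\times n$ matrix with nonbacktracking matrix $\mathsf B$.
\begin{enumerate}
\item[(a)] Suppose the entries $X_{ij}$, $i\le j$, are independent and centered, with $\sum_j\E X_{ij}^2\le1$, $\E X_{ij}^2\le2/n$ and $|X_{ij}|\le1/q$, where $1\le q\le n^{1/10}/2$. Then $\mathsf B$ has spectral radius at least $1+\xi$ with probability at most $Cn^{3-cq\log(1+\xi)}$, for absolute constants $c,C>0$.
\item[(b)] If $\lambda^2\ne X_{ij}^2$ for all $i,j$, then $\lambda$ is an eigenvalue of $\mathsf B$ exactly when the following matrix is singular:
\[
I+\diag\Big(\sum_j\frac{X_{ij}^2}{\lambda^2-X_{ij}^2}\Big)-\Big(\frac{\lambda X_{ij}}{\lambda^2-X_{ij}^2}\Big)_{ij}.
\]
\end{enumerate}
\end{fact}

\section{A private spectral method}\label{sec:mechanism}

This section contains the general mechanism. It accesses the dataset only through a convex measure of how far a matrix is from the data.

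\begin{definition}[Relaxation]\label{def:relax}
A \emph{$(\theta,\Delta)$-relaxation} assigns to each dataset $Y$ a convex function $\cD_Y$ from symmetric $n\times n$ matrices to $[0,\infty)$, whose epigraph has a semidefinite description of polynomial size, such that for all $M,M'$:
\begin{enumerate}
\item[(R1)] $|\cD_Y(M)-\cD_{Y'}(M)|\le\Delta/n$ whenever $Y,Y'$ are adjacent;
\item[(R2)] $|q_M(u)-q_{M'}(u)|\le\theta\,(1+\cD_Y(M)+\cD_Y(M'))$ for all $u\in\cQ$.
\end{enumerate}
\end{definition}

\begin{definition}[Witness]\label{def:witness}
Let $g,\rho\in(0,1]$ and $R\ge1$, and let $\phi_1,\dots,\phi_k\in\R^n$ have norm at most $\sqrt n$. A symmetric matrix $M_0$ is a \emph{$(g,\rho,R)$-witness} for $\phi_1,\dots,\phi_k$ if:
\begin{enumerate}
\item[(W1)] $M_0+L_0\succeq0$ for some symmetric $L_0$ with $\normf{L_0}\le R$;
\item[(W2)] $q_{M_0}(u_0)\le-g$ for some $u_0\in\cQ$;
\item[(W3)] every $u\in\cQ$ with $q_{M_0}(u)\le-g/2$ satisfies $\max_j|\ip{u,\phi_j}|\ge\rho n$.
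\end{enumerate}
\end{definition}

\begin{theorem}[Private spectral method]\label{thm:mechanism}
For all $g,\rho,R$ there are $\theta,c,C>0$ with the following property. For every $(\theta,\Delta)$-relaxation and every $\eps>0$, there is an $\eps$-DP algorithm that runs in time $(n/\min\{1,\eps\})^{O(1)}$ and outputs $z\in\R^n$ and $\hat x\in\sbits^n$.

Let $s=\min\{1,\eps/\Delta\}$. Suppose $\cD_Y(M_0)\le g/100$ for some $(g,\rho,R)$-witness $M_0$ for $\phi_1,\dots,\phi_k$. Then on input $Y$, with probability at least $1-Cke^{-cs^2n}$,
\[
\norm z\le3\sqrt n\qquad\text{and}\qquad\max_j|\ip{z,\phi_j}|\ge csn.
\]
If all $\phi_j$ lie in $\cQ$, then with the same probability $\max_j|\ip{\hat x,\phi_j}|\ge csn$.
\end{theorem}

The algorithm does not know $M_0$ or the $\phi_j$. Its parameters are
\[
\sigma=\frac g{50},\qquad\beta=\frac g{100R^2},\qquad\theta=\frac{\beta\sigma^2}{100},\qquad K=\beta^{-1/2},\qquad\tau=s\cdot\min\Big\{\frac\rho{40},\frac1{4(2K+5)}\Big\}.
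\]
We also fix $T=T(\rho)$ so large that $\E\cosh(\mathbf w-\clip_T\mathbf w)\le1+\rho^2/1600$ for $\mathbf w\sim N(0,1)$.

Let $(M,L)$ range over pairs of symmetric matrices with $M+L\succeq0$, and define
\begin{align*}
F_Y(M,L)&:=\cD_Y(M)+\beta\normf L^2,& F_Y^*&:=\min_{M,L}F_Y(M,L),\\
\Psi_Y(u)&:=\sigma\norm u^2+n\max_{M,L}\{q_M(u)-F_Y(M,L)\},&\chi_Y&:=\min\{1,\max\{0,2-2F_Y^*\}\},\\
h_Y(z)&:=\max_{u\in\cQ}\{\sigma\ip{z,u}-\Psi_Y(u)\}.
\end{align*}
By (R2), $F_Y$ has bounded sublevel sets and these extrema are attained for $u\in\cQ$. The factor $\chi_Y$ switches the mechanism off on inputs for which sampling might be hard.

\begin{algorithm}[Conjugate exponential mechanism]\label{alg:main}\mbox{}\\
\textbf{Input:} Dataset $Y$.\\
\textbf{Operations:}
\begin{enumerate}
\item Sampling: draw $z$ from the ball $\cB=\{\norm z\le3\sqrt n\}$ with density $p_Y$ proportional to
\[
f_Y(z):=\exp\big(-\norm z^2/2+\tau\chi_Yh_Y(z)\big).
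\]
\item Rounding: draw independent signs $\hat x_i$ with means $\clip_T(z_i)/T$. Return $(z,\hat x)$.
\end{enumerate}
\end{algorithm}

We first analyze this idealized algorithm and then show how to implement it.

\subsection{Privacy analysis}

\begin{lemma}[Privacy]\label{lem:privacy}
Algorithm~\ref{alg:main} is $(\eps/2)$-DP.
\end{lemma}
\begin{proof}
Let $Y,Y'$ be adjacent. By (R1), $|h_Y-h_{Y'}|\le\Delta$ pointwise and $|\chi_Y-\chi_{Y'}|\le2\Delta/n$. If $\chi_Y=\chi_{Y'}=0$ the two densities agree, so assume $\chi_Y>0$.

Then $F_Y^*\le1$, so a minimizer $(M^*,L^*)$ of $F_Y$ has $\normf{L^*}\le K$. Hence $\Psi_Y(u)\ge n(q_{M^*}(u)-1)\ge-(K+1)n$ on $\cQ$. Also $\Psi_Y(0)\le0$. It follows that $0\le h_Y\le(K+2)n$ on $\cB$, and there
\[
|\chi_Yh_Y-\chi_{Y'}h_{Y'}|\le|\chi_Y-\chi_{Y'}|\,h_Y+\chi_{Y'}|h_Y-h_{Y'}|\le(2K+5)\Delta.
\]
So $|\log(f_Y/f_{Y'})|\le\eps/4$, and $|\log(p_Y/p_{Y'})|\le\eps/2$. Rounding is post-processing.
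\end{proof}

\subsection{Utility analysis}

\begin{lemma}[Utility]\label{lem:utility}
Suppose $\cD_Y(M_0)\le g/100$ for a witness $M_0$ as in Theorem~\ref{thm:mechanism}, and let $\alpha=\tau\sigma$. With probability $1-O(k)e^{-\Omega(\alpha^2n)}$, the output of Algorithm~\ref{alg:main} satisfies $\max_j|\ip{z,\phi_j}|\ge\alpha\rho n/4$. If all $\phi_j$ lie in $\cQ$, it also satisfies $\max_j|\ip{\hat x,\phi_j}|\ge\alpha\rho n/(16T)$ with this probability.
\end{lemma}
\begin{proof}
We have $F_Y^*\le F_Y(M_0,L_0)\le g/50$, so $\chi_Y=1$.

\emph{Maximizers correlate with the signal.} By (R2), every pair satisfies $q_M(u)-F_Y(M,L)\le q_{M_0}(u)+2\theta$. Hence, on $\cQ$,
\[
q_{M_0}(u)-\tfrac g{50}\le\tfrac1n\Psi_Y(u)\le q_{M_0}(u)+\tfrac{2g}{50}.
\]
Let $z\in\cB$ and let $u$ attain $h_Y(z)$. Then $\Psi_Y(u)\le\Psi_Y(u_0)+6\sigma n$, so $q_{M_0}(u)\le-g+9g/50\le-g/2$. By (W3), $\ip{u,\phi}\ge\rho n$ for some $\phi\in\{\pm\phi_1,\dots,\pm\phi_k\}$.

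\emph{Removing the ball.} Let $\cG$ be the standard Gaussian measure on $\R^n$, and let $\nu$ be the probability measure proportional to $e^{\tau h_Y}d\cG$. The function $\tau h_Y$ is $\alpha\sqrt n$-Lipschitz. Gaussian concentration gives $\E_\cG e^{2\tau(h_Y-\E_\cG h_Y)}\le e^{2\alpha^2n}$. By Jensen's inequality and Cauchy--Schwarz, every event $E$ satisfies
\begin{equation}\label{eq:transfer}
\nu(E)\le e^{\alpha^2n}\,\cG(E)^{1/2}.
\end{equation}
Since $\cG(\R^n\setminus\cB)\le e^{-2n}$, we get $\nu(\cB)\ge1/2$. Thus $p_Y(E)\le2\nu(E\cap\cB)$, and it suffices to bound failure probabilities under $\nu$.

\emph{The sample correlates with the signal.} For each of the $2k$ choices of $\phi$, let $E_\phi$ be the set of $z$ such that $\ip{z,\phi}\le\alpha\rho n/4$ and some $u$ attaining $h_Y(z)$ has $\ip{u,\phi}\ge\rho n$. Let $t=\alpha\rho$. For $z\in E_\phi$, using the same $u$ at the point $z+t\phi$ gives $\tau h_Y(z+t\phi)\ge\tau h_Y(z)+t^2n$. So the shift by $t\phi$ raises the logarithm of the Lebesgue density of $\nu$ by at least
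\[
t^2n-t\ip{z,\phi}-t^2\norm\phi^2/2\ge t^2n/4.
\]
Therefore $\nu(E_\phi)\le e^{-t^2n/4}\nu(E_\phi+t\phi)\le e^{-t^2n/4}$. By the first step, every $z\in\cB$ outside these $2k$ sets has $\ip{z,\phi}>\alpha\rho n/4$ for some $\phi$.

\emph{Rounding.} Let $\phi\in\cQ$ and $r(y)=y-\clip_T(y)$. The function $r$ is odd, and $\cosh(\lambda y)-1\le\lambda^2(\cosh y-1)$ for $|\lambda|\le1$. By the choice of $T$, this gives $\E_\cG e^{\lambda\phi_ir(z_i)}\le\exp(\lambda^2\rho^2/1600)$. Taking $\lambda=40\alpha/\rho\le1$, we get
\[
\cG\Big(\sum_i\phi_ir(z_i)\ge\alpha\rho n/8\Big)\le e^{-5\alpha^2n+\alpha^2n}.
\]
By \eqref{eq:transfer}, this event has $\nu$-measure at most $e^{-\alpha^2n}$. Outside these $2k$ further events, some $\phi$ has $\E[\ip{\hat x,\phi}\mid z]\ge\alpha\rho n/(8T)$. Hoeffding's inequality finishes the proof.
\end{proof}

\subsection{Sampling in polynomial time}

\begin{lemma}[Few nonconvex directions]\label{lem:stability}
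Suppose $F_Y^*\le1$. In polynomial time one can compute an orthogonal projector $\Pi$ of rank at most $16K^2/\sigma^2$ such that $\Psi_Y(u)+K\norm{\Pi u}^2$ is $\sigma$-strongly convex on $\cQ$.
\end{lemma}
\begin{proof}
Compute a minimizer $(M^*,L^*)$ of $F_Y$. Let $\Pi$ project onto the eigenvectors of $L^*$ with eigenvalue above $\sigma/4$. Since $\normf{L^*}\le K$, the rank bound holds and $L^*\preceq\frac\sigma4I+K\Pi$.

Call $(M,L)$ \emph{active} if it attains the maximum in $\Psi_Y(u)$ for some $u\in\cQ$. For such a pair write $F=F_Y(M,L)$. Comparing it with $(M^*,L^*)$ and using (R2),
\[
F-F_Y^*\le q_M(u)-q_{M^*}(u)\le\theta(1+F+F_Y^*)\le3\theta+\theta(F-F_Y^*).
\]
So $F-F_Y^*\le4\theta$. On the other hand, $F_Y$ is a convex function plus $\beta\normf L^2$, minimized over a convex set. Hence $F-F_Y^*\ge\beta\normf{L-L^*}^2$, and $\normf{L-L^*}\le\sigma/5$.

Every active pair therefore has $L\preceq\frac\sigma2I+K\Pi$, and so $M+\sigma I+K\Pi\succeq\frac\sigma2I$. On $\cQ$, the function $\Psi_Y(u)+K\norm{\Pi u}^2$ is the maximum over active pairs of $u^\top(M+\sigma I+K\Pi)u-nF_Y(M,L)$. Each of these quadratics is $\sigma$-strongly convex, so their maximum is too.
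\end{proof}

\begin{lemma}[Sampling]\label{lem:sampling}
Let $\eta,\xi\in(0,1)$. For every $Y$, in time $\mathrm{poly}(n,1/\eta,\log(1/\xi))$, one can sample up to total variation distance $\xi$ from a density that lies between $e^{-3\eta}p_Y$ and $e^{3\eta}p_Y$.
\end{lemma}
\begin{proof}
If $\chi_Y=0$, apply Fact~\ref{fact:logconcave}. Otherwise take $\Pi$ from Lemma~\ref{lem:stability}. Let $\cN$ be a grid in its range such that every $u\in\cQ$ has $K\norm{\Pi u-a}^2\le\eta$ for some $a\in\cN$. We can take $|\cN|=(n/\eta)^{O(1)}$. For $a\in\cN$ define
\[
h_a(z):=\max_{u\in\cQ}\{\sigma\ip{z,u}-\Psi_Y(u)-K\norm{\Pi u-a}^2\},\qquad f_a(z):=e^{-\norm z^2/2+\tau\chi_Yh_a(z)}.
\]
Then $h_Y-\eta\le\max_ah_a\le h_Y$, so $e^{-\eta}f_Y\le\max_af_a\le f_Y$.

By Lemma~\ref{lem:stability}, evaluating $h_a$ is a concave maximization. Moreover, $h_a(z)$ is the conjugate of a $\sigma$-strongly convex function, evaluated at $\sigma z$. Its gradient is therefore $\sigma$-Lipschitz. Since $\tau\sigma<1$, the function $\log f_a$ is concave. It is also $4\sqrt n$-Lipschitz on $\cB$.

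Use Fact~\ref{fact:logconcave} to compute estimates $\tilde Z_a$ within a factor $e^{\pm\eta}$ of $Z_a=\int_\cB f_a$. Then use rejection sampling in the style of Karp and Luby \cite{KL83}. Draw $a$ with probability proportional to $\tilde Z_a$, draw $z$ from $f_a/Z_a$, and accept with probability $\max_bf_b(z)/\sum_bf_b(z)$. An accepted point has density proportional to
\[
\max_bf_b(z)\cdot\frac{\sum_a(\tilde Z_a/Z_a)f_a(z)}{\sum_af_a(z)}\ \in\ [e^{-2\eta}f_Y(z),\,e^\eta f_Y(z)].
\]
After normalization this is within a factor $e^{\pm3\eta}$ of $p_Y$. The same holds after averaging over accurate estimates $\tilde Z_a$.

Each round accepts with probability at least $1/|\cN|$. Stop after $\lceil|\cN|\log(2/\xi)\rceil$ rounds, and return $0$ if none accepted. Run the calls to Fact~\ref{fact:logconcave} so that their failure probabilities and sampling errors sum to at most $\xi/2$.
\end{proof}

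\begin{proof}[Proof of Theorem~\ref{thm:mechanism}]
Add two post-processing steps to Algorithm~\ref{alg:main}. First, round each $z_i$ toward zero to a multiple of $1/n$, so that the output lies in a product set $\cO$ of size $n^{O(n)}$. Second, with probability $e^{-n}$, replace the output by a uniform element of $\cO$. The resulting law $P_Y$ is $(\eps/2)$-DP by Lemma~\ref{lem:privacy}, and it gives each point mass at least $e^{-n}/|\cO|$.

Now implement the sampling step by Lemma~\ref{lem:sampling}, with $\eta=\min\{1,\eps\}/16$ and $\xi=\eta e^{-n}/(10|\cO|)$. The additive error $\xi$ is at most $\eta/10$ times the mass of any point. So the law of the output is within a factor $e^{\pm4\eta}$ of $P_Y$ at every point. The algorithm is thus $(\eps/2+8\eta)$-DP, and hence $\eps$-DP.

Utility follows from Lemma~\ref{lem:utility}, because $\alpha=\Theta(s)$. Rounding $z$ changes $\ip{z,\phi_j}$ by at most $1$. This is negligible unless $s^2n=O(1)$, and then the claim is vacuous for large $C$.
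\end{proof}

\subsection{Relaxations for edge and node privacy}

From now on a dataset is a symmetric matrix $Y$ with zero diagonal. Fix a public symmetric matrix $H_0$ and $t\in[-1,1]$, and let
\[
\cH(N):=H_0-N+t\diag(N\one).
\]

If adjacent datasets differ in one symmetric pair of entries, by at most $b$, then
\begin{equation}\label{eq:edge}
\cD_Y(M):=\frac{\norm{M-\cH(Y)}_1}{\theta n}
\end{equation}
is a $(\theta,4b/\theta)$-relaxation. Indeed, $\norm{\cH(Y)-\cH(Y')}_1\le4b$, and $|q_E(u)|\le\norm E_1/n$ for all $E$ and all $u\in\cQ$. Node privacy takes more work.

\begin{lemma}[Node relaxation]\label{lem:node}
Suppose adjacent datasets differ only in one row and the corresponding column. For all $\theta,B>0$ there is a $(\theta,\Delta)$-relaxation with $\Delta=32B^2/\theta^2$ such that
\begin{equation}\label{eq:complete}
\cD_Y(M)\le\frac{\Delta|S|}n+\frac{\norm{M-\cH(Y^S)}_1}{\theta n}\qquad\text{whenever }\norm{Y^S}\le B.
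\end{equation}
\end{lemma}
\begin{proof}
Consider the following system in vectors $e,w_i,a_{ij},b_{ij}$, for $i,j\in[n]$, and a symmetric matrix $N$:
\begin{equation}
\left\{\begin{aligned}
&\norm e=1,\qquad\norm{w_i}\le1,\qquad N_{ij}=\ip{a_{ij},e},\\
&\ip{a_{ij},w_j}=\ip{b_{ij},e},\qquad\ip{b_{ij},w_i}=Y_{ij}\ip{w_i,w_j},\\
&\textstyle\sum_j\norm{\sum_iy_ia_{ij}}^2\le B^2\norm y^2,\qquad\sum_i\norm{\sum_jy_jb_{ij}}^2\le B^2\norm y^2\qquad\forall y\in\R^n.
\end{aligned}\right\}\tag{$\cP(Y)$}
\end{equation}
These are linear and semidefinite constraints on the Gram matrix. The feasible set is compact, and taking the vectors mutually orthogonal, with all but $e$ short, gives a strictly feasible point. The \emph{cost} of a solution is $\omega=\frac1n\sum_i\norm{e-w_i}^2$. Define the convex function
\[
\cD_Y(M):=\min_{\cP(Y)}\Big\{\Delta\omega+\frac{\norm{M-\cH(N)}_1}{\theta n}\Big\}.
\]
For \eqref{eq:complete}, take $N=Y^S$, $w_i=1_{i\notin S}\,e$, $a_{ij}=N_{ij}e$ and $b_{ij}=N_{ij}w_j$.

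\emph{Property (R1).} Suppose $Y'$ differs from $Y$ at the index $v$. In a solution of $\cP(Y)$, set $w_v=0$ and $b_{iv}=0$ for all $i$. This gives a solution of $\cP(Y')$ with the same $N$, and the cost grows by at most $1/n$.

\emph{Property (R2).} Let $\norm E_*=\frac1n\sup\sum_{ij}E_{ij}\ip{p_i,r_j}$, where the supremum is over vectors of norm at most one. Take two solutions of $\cP(Y)$, and mark the second with primes. Write $\Gamma_{ij}=\ip{w_i,w_j}$. The constraints give
\[
N_{ij}-Y_{ij}\Gamma_{ij}=\ip{a_{ij},e-w_j}+\ip{b_{ij},e-w_i}.
\]
Applying the last line of $\cP(Y)$ to each coordinate of the vectors $p_i$, and then Cauchy--Schwarz, we get
\[
\sum_{ij}\ip{a_{ij},e-w_j}\ip{p_i,r_j}=\sum_j\Big\langle\sum_ia_{ij}\otimes p_i,\ (e-w_j)\otimes r_j\Big\rangle\le Bn\sqrt\omega.
\]
The term with $b_{ij}$ is bounded in the same way, so $\norm{N-Y\circ\Gamma}_*\le2B\sqrt\omega$.

The constraints also imply $\norm N\le B$. Hence the arrays $N_{ij}e'$ and $N_{ij}w_j'$ satisfy the last line of $\cP(Y)$ in place of $a_{ij}$ and $b_{ij}$. Since
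\[
N_{ij}-N_{ij}\Gamma'_{ij}=\ip{N_{ij}e',e'-w_j'}+\ip{N_{ij}w_j',e'-w_i'},
\]
the same argument gives $\norm{N-N\circ\Gamma'}_*\le2B\sqrt{\omega'}$.

The map $E\mapsto E\circ\Gamma'$ does not increase $\norm\cdot_*$, as one sees by replacing $p_i,r_j$ with $p_i\otimes w_i',r_j\otimes w_j'$. So $\norm{N-Y\circ\Gamma\circ\Gamma'}_*\le2B(\sqrt\omega+\sqrt{\omega'})$. By symmetry the same bound holds for $N'$. Finally, $u^\top\diag(E\one)u=(u\circ u)^\top E\one$. Therefore, for $u\in\cQ$,
\[
|q_{\cH(N)}(u)-q_{\cH(N')}(u)|\le2\norm{N-N'}_*\le8B(\sqrt\omega+\sqrt{\omega'})\le\theta(1+\Delta\omega+\Delta\omega').
\]
Apply this to the solutions attaining $\cD_Y(M)$ and $\cD_Y(M')$, and add the two $\ell_1$ terms.
\end{proof}

\section{Private recovery for stochastic block models}\label{sec:sbm}

We construct witnesses for constant degree in Section~\ref{sec:sparse} and for large degree in Section~\ref{sec:dense}. Section~\ref{sec:boost} amplifies the result, and Section~\ref{sec:lower} proves the lower bound.

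\subsection{Weak recovery at constant degree}\label{sec:sparse}

Consider Model~\ref{model:general} with $\mu_2^2>d$, which forces $d>1$. Let $f_1=\one,f_2,\dots,f_k$ be eigenvectors of $P\diag(\pi)$ for $\mu_1,\dots,\mu_k$, orthonormal in $L^2(\pi)$. Let $\phi_j=(f_j(x_i))_{i\in[n]}$. Constants in this subsection depend on $\pi$ and $P$.

\begin{theorem}\label{thm:sparse}
There are $c,C,\eta>0$ such that for every $\eps>0$, with $s=\min\{1,\eps\}$, there is an $\eps$-node-private algorithm running in time $(n/s)^{O(1)}$ with the following guarantee. W.h.p.\ over $\mathbf G$, on every input obtained from $\mathbf G$ by rewiring at most $\eta n$ vertices, the output $\hat x\in\sbits^n$ satisfies $\max_{j\ge2}|\ip{\hat x,\phi_j}|\ge csn$ with probability at least $1-Ce^{-cs^2n}$.
\end{theorem}

Fix $t$ with $t\mu_2>1$, $t^2d<1$, and $t\mu_j\ne1$ for all $j$. Let $H=H(t)$ be the Bethe Hessian from \eqref{eq:ihara}, and let $M_0=H+\frac dnJ$.

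\begin{lemma}[Spectrum of the Bethe Hessian]\label{lem:bethe}
There is $g\in(0,1]$ such that for every fixed $\xi>0$, w.h.p.:
\begin{enumerate}
\item[(a)] $M_0$ has at most $k$ negative eigenvalues;
\item[(b)] $M_0+\frac dn\sum_{j\ge2}\phi_j\phi_j^\top\succeq-\xi I$;
\item[(c)] $q_{M_0}(u_0)\le-g$ for some $u_0\in\cQ$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\cJ=\{j:t\mu_j>1\}$. By \eqref{eq:ihara} and Fact~\ref{fact:blm}, w.h.p.\ the polynomial $\det H(\cdot)$ has at most $|\cJ|$ zeros between $0$ and $t$, counted with multiplicity. The eigenvalues of $H(\cdot)$ can be labeled as analytic functions, and all equal $1$ at $0$. Each one that is negative at $t$ contributes a zero. So $H$ has at most $|\cJ|$ negative eigenvalues, and so does $M_0\succeq H$.

(b) Let $A_\ell$ count nonbacktracking walks of length $\ell$. Then $A_0=I$, $A_1=A$, $A^2=A_2+D$, and $AA_\ell=A_{\ell+1}+(D-I)A_{\ell-1}$ for $\ell\ge2$. Collecting powers of $t$ gives, for $m\ge2$,
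\[
H\sum_{\ell=0}^mt^\ell A_\ell=(1-t^2)I-t^{m+1}A_{m+1}+t^{m+2}(D-I)A_m.
\]
For $j\in\cJ$ and $m\ge3$, define
\[
\psi_{j,0}=\phi_j,\qquad\psi_{j,\ell}=(A_\ell-\mu_jA_{\ell-1})\phi_j\quad(\ell\ge1),\qquad v_j=\sum_{\ell=0}^mt^\ell\psi_{j,\ell}.
\]
Let $c_j=(1-t^2)(t\mu_j-1)\in(0,d]$. The identity above, for $m$ and for $m-1$, yields
\begin{equation}\label{eq:Hv}
Hv_j=-c_j\phi_j-t^{m+1}\psi_{j,m+1}+t^{m+2}(D-I)\psi_{j,m}.
\end{equation}

On the tree of Fact~\ref{fact:local}, $(A_\ell\phi_j)(o)$ is the sum of $f_j$ over generation $\ell$. So for $\ell\ge1$, given generations $0,\dots,\ell-1$, the variable $\psi_{j,\ell}(o)$ has mean zero. Its conditional variance is at most $d\norm{f_j}_\infty^2$ times the size of generation $\ell-1$. Every vertex has $\mathrm{Poisson}(d)$ children, and hence
\[
\E\big[(1+\deg o)^2\psi_{j,\ell}(o)^2\big]=O(d^\ell),\qquad\E[v_j(o)\phi_{j'}(o)]=1_{j=j'}\quad\text{for all }j'\in[k].
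\]
Let $V$ and $\Phi$ have columns $v_j/\sqrt n$ and $\phi_j/\sqrt n$ for $j\in\cJ$. Let $\Sigma=\diag(c_j)$ and $\zeta=(|t|\sqrt d)^m$. By Fact~\ref{fact:local} and \eqref{eq:Hv}, for every fixed $m$, w.h.p.
\[
\norm V=O(1),\qquad V^\top\Phi=I+o(1),\qquad HV=-\Phi\Sigma+O(\zeta),\qquad V^\top HV=-\Sigma+O(\zeta).
\]
The errors are in spectral norm, and the implied constants do not depend on $m$.

For large $m$, the form $H$ is thus negative definite on the column span of $V$, which has dimension $|\cJ|$. By the count in (a), it is nonnegative on the $H$-orthogonal complement of this span. Applied to the vectors $y-V(V^\top HV)^{-1}V^\top Hy$, this says
\[
H\succeq HV(V^\top HV)^{-1}V^\top H=-\Phi\Sigma\Phi^\top+O(\zeta).
\]
Take $m$ large in terms of $\xi$. Since $c_j\le d$ and $\phi_1\phi_1^\top=J$, we obtain (b).

(c) We have $\ip{v_2,\one}/n\to0$. So we can fix $m$, independently of $\xi$, such that $q_{M_0}(v_2)$ converges in probability to a limit that is at most $-c_2/2$. By Fact~\ref{fact:local}, $q_{M_0}(\clip_{T}v_2)$ also converges for every fixed $T$. By dominated convergence on the tree, its limit tends to the former one as $T\to\infty$. Take $u_0=\clip_T(v_2)/T$ for a large constant $T$.
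\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Apply Lemma~\ref{lem:bethe} with $\xi=g/4$. By (a) and (b), $M_0$ has at most $k$ negative eigenvalues, each at least $-2d-1$. This gives (W1), and (c) is (W2). By (b), $q_{M_0}(u)\le-g/2$ implies $d\sum_{j\ge2}\ip{u,\phi_j}^2\ge gn^2/4$ for $u\in\cQ$. So $M_0$ is a witness with constant parameters for the vectors $\phi_j/\norm{f_j}_\infty\in\cQ$, $j\ge2$. Let $\theta$ be the corresponding constant in Theorem~\ref{thm:mechanism}.

Use Lemma~\ref{lem:node} with $Y=tA$ and $H_0=(1-t^2)I+\frac dnJ$, so that $\cH(Y)=M_0$. Let $S$ be the set of vertices of degree above $B$. Then $\norm{Y^S}\le B$, and \eqref{eq:complete} gives
\[
\cD_Y(M_0)\le\frac1n\sum_{i\in S}\Big(\frac{32B^2}{\theta^2}+\frac{4\deg i}\theta\Big).
\]
By Fact~\ref{fact:local} and the Poisson tail bound, this is w.h.p.\ at most $g/200$ for a large constant $B$. By (R1), rewiring $\eta n$ vertices adds at most $\eta\Delta$. Take $\eta=g/(200\Delta)$ and apply Theorem~\ref{thm:mechanism}.
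\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Return $\{i:\hat x_i=1\}$. Let $m_a$ be the average of $\hat x$ on community $a$. For $j\ge2$ we have $\sum_a\pi_af_j(a)=0$, and so
\[
\tfrac1n|\ip{\hat x,\phi_j}|=\Big|\sum_a\pi_af_j(a)(m_a-m_1)\Big|+o(1)\le\max_a|m_a-m_1|+o(1).
\]
The claim follows from Theorem~\ref{thm:sparse}.
\end{proof}

\subsection{Weak recovery at large degree}\label{sec:dense}

We return to the setting of Theorem~\ref{thm:weak}. Constants now depend only on $\kappa$, unless stated otherwise. Let
\[
b=\frac1{\gamma\sqrt d},\qquad b_0=(1+\kappa)^{-1/2}\ge b,\qquad\kappa_1=(1-b_0)^2,\qquad\vartheta=2b+\frac{\kappa_1}2,
\]
\[
W=\frac{A-\E A}{\sqrt d},\qquad Y=\frac{A-\frac dn(J-I)}{\gamma d}=bW+\frac{xx^\top-I}n.
\]
The next two lemmas show that $\vartheta$ separates the bulk of $Y$ from a delocalized outlier.

\begin{lemma}[Bulk]\label{lem:bulk}
For every $\xi\in(0,1]$ there is $d_0$ such that for $d\ge d_0$, w.h.p.
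\[
\pm W\preceq(1+\xi)I+D/d\qquad\text{and}\qquad|S|+\norm{Y-Y^S}_1\le\xi n,
\]
where $S=\{i:\deg i>(1+\xi)d\}$.
\end{lemma}
\begin{proof}
Every expected degree is at most $(1+n^{-1/3})d$. Apply Fact~\ref{fact:bbk}(a) to $W/\sqrt{1+n^{-1/3}}$ with $q=\min\{\sqrt d,n^{1/10}/2\}$. For large $d_0$, w.h.p.\ the nonbacktracking matrix of $X=\pm W/(1+\xi/2)$ has spectral radius below $1$.

The matrix in Fact~\ref{fact:bbk}(b) is then nonsingular for all $\lambda\ge1$, and it tends to $I$ as $\lambda\to\infty$. So it is positive definite at $\lambda=1$. Write $X_{ij}/(1-X_{ij}^2)=X_{ij}+X_{ij}^3/(1-X_{ij}^2)$, and bound the second matrix by the diagonal matrix of its absolute row sums. This gives
\[
X\preceq I+\diag\Big(\sum_j\frac{X_{ij}^2}{1-|X_{ij}|}\Big).
\]
The first claim follows, since $|X_{ij}|\le d^{-1/2}$ and $\sum_jW_{ij}^2\le(\deg i)/d+4d/n$.

For the second claim, let $Z=\sum_i\max\{0,\deg i-(1+\xi/2)d\}$. Each degree has variance at most $2d$, so $\E Z\le8n/\xi$. By Efron--Stein, $\Var Z\le4nd$. Thus $Z\le8n/\xi+n^{2/3}\sqrt d$ w.h.p. Row $i$ of $Y$ has $\ell_1$-norm at most $(\deg i+d)/\sqrt d$. For $i\in S$ we have $\deg i+d\le\frac6\xi(\deg i-(1+\xi/2)d)$. Hence $|S|+\norm{Y-Y^S}_1\le18Z/(\xi\sqrt d)$, which is at most $\xi n$ for large $d_0$ and $n$.
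\end{proof}

\begin{lemma}[Outlier]\label{lem:outlier}
There are $g\in(0,1]$ and $d_0$ such that for $d\ge d_0$, w.h.p.\ $\min_{u\in\cQ}q_{\vartheta I-Y}(u)\le-2g$.
\end{lemma}
\begin{proof}
Write $M=\vartheta I-Y$. One edge changes the minimum by at most $2/(\gamma dn)$, so its variance is at most $4/n$. It therefore suffices to show that the minimum is at most $-3g$ with probability at least $1/2$. We show this eventually along every parameter sequence with $d\to\infty$, with $g$ independent of the sequence. This implies the existence of $d_0$.

Let $U_0=1$, $U_1(y)=y$ and $U_{\ell+1}(y)=yU_\ell(y)-U_{\ell-1}(y)$. These polynomials are orthonormal for the semicircle law. Put
\[
v=\sum_{\ell=0}^mb^\ell U_\ell(W)x,\qquad\Sigma=\sum_{\ell=0}^mb^{2\ell}.
\]
By Lemma~\ref{lem:moments}, up to errors that vanish in probability, $\norm v^2/n=\Sigma$, $\ip{v,x}/n=1$ and $b\,q_W(v)=2(\Sigma-1)$. Hence $q_M(v)=1-(2-\vartheta)\Sigma+o(1)$. As $m\to\infty$, the main term converges, uniformly in $b\le b_0$, to
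\[
\frac{\kappa_1/2-(1-b)^2}{1-b^2}\le-\frac{\kappa_1}2.
\]
Fix $m=m(\kappa)$ such that $q_M(v)\le-\kappa_1/3$ w.h.p.

It remains to truncate $v$. Let $\Omega=6I+D/d$. Lemma~\ref{lem:bulk} with $\xi=1$ gives $\pm M\preceq\Omega$ w.h.p. By Lemma~\ref{lem:moments} and Markov's inequality, with probability at least $2/3$ we have $\sum_iv_i^4+\sum_i\Omega_{ii}^4\le C_1n$, for a constant $C_1$. Let $u=\clip_T(v)$ and $r=v-u$. By H\"older's inequality,
\[
v^\top\Omega v=O(n),\qquad r^\top\Omega r\le\frac1T\sum_i\Omega_{ii}|v_i|^3=O(n/T).
\]
Therefore
\[
|v^\top Mv-u^\top Mu|=|r^\top M(u+v)|\le2\sqrt{r^\top\Omega r\cdot v^\top\Omega v}=O(n/\sqrt T).
\]
For a large constant $T$ we get $q_M(u/T)\le-\kappa_1/(4T^2)=:-3g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
The claim is vacuous if $\eps_*<n^{-1/2}$. So we may assume $\eps\ge n^{-3/2}$, and all running times are then polynomial in $n$.

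\emph{Large degree.} Take $g$ from Lemma~\ref{lem:outlier}, $\rho=\sqrt g/2$ and $R=1$, and let $\theta$ be given by Theorem~\ref{thm:mechanism}. Apply Lemma~\ref{lem:bulk} with $\xi=\min\{\kappa_1/4,\ g\theta^2/10^5\}$. Let $d_0$ be large enough for both lemmas, and suppose $d\ge d_0$.

Let $M_0=\vartheta I-Y^S$. W.h.p.\ $\norm{bW^S}\le b(2+2\xi)\le\vartheta$. Hence
\[
\norm{Y^S}\le4\qquad\text{and}\qquad M_0+\tfrac1nx^S(x^S)^\top\succeq0,
\]
which gives (W1). Property (W2) follows from Lemma~\ref{lem:outlier} and $\norm{Y-Y^S}_1\le gn$. If $u\in\cQ$ and $q_{M_0}(u)\le-g/2$, then $|\ip{u,x}|\ge|\ip{u,x^S}|-|S|\ge(\sqrt{g/2}-\xi)n\ge\rho n$. So $M_0$ is a witness for $x$.

Take $\cH(N)=\vartheta I-N$. For node privacy, Lemma~\ref{lem:node} with $B=4$ gives $\Delta=512/\theta^2$ and $\cD_Y(M_0)\le\Delta\xi\le g/100$. For edge privacy, \eqref{eq:edge} gives $\Delta=4/(\theta\gamma d)$ and $\cD_Y(M_0)\le\xi/\theta\le g/100$. In both cases $\eps/\Delta=\Theta(\eps_*)$, and Theorem~\ref{thm:mechanism} applies.

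\emph{Bounded degree.} Suppose $d<d_0$. Node privacy implies edge privacy, and $\eps\ge\eps\gamma d/d_0$. So it suffices to treat node privacy. First add each missing edge independently with probability $\kappa d/(4n)$, which preserves privacy. For large $n$, the result is a block model whose parameters lie in the compact set
\[
\{(d,\gamma):\ \gamma^2d\ge1+\kappa/2,\ \ 0<\gamma\le1-\kappa/10,\ \ d\le2d_0\}.
\]
Each point of this set is an instance of Model~\ref{model:general} with $\mu_2=\gamma d$ and $\phi_2=x$. Theorem~\ref{thm:sparse} provides an algorithm and constants $c,C,\eta$ for that point. For all parameters in a small neighborhood of the point, the two random graphs can be coupled to differ in at most $\eta n$ edges w.h.p. The same algorithm therefore works on the whole neighborhood. Finitely many neighborhoods cover the set, so the constants can be chosen uniformly.
\end{proof}

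\subsection{From weak recovery to the optimal rate}\label{sec:boost}

We split the graph into about $\Lambda$ independent block models, run weak recovery on each, and take a weighted vote. The splitting step is a variant of graph cloning \cite{BBH19}. Its proof is in Appendix~\ref{sec:deferred}.

\begin{lemma}[Splitting]\label{lem:split}
Let $m,r\ge1$ be integers, $p\in(0,1/10]$, $\gamma\in(0,1]$ and $\gamma'=\gamma/(4r)$. Let $Q_\pm$ be the law of $m$ independent $\mathrm{Bernoulli}((1\pm\gamma')p/m)$ bits, conditioned on at most $r$ ones. There is an explicit Markov kernel from $\{0,1\}$ to strings with at most $r$ ones that maps $\mathrm{Bernoulli}((1\pm\gamma)p)$ to $Q_\pm$, for both signs.
\end{lemma}

Let $r=\lceil4/\kappa\rceil$ and $m=\lfloor\Lambda/(32r^2)\rfloor$.

\begin{algorithm}[Private recovery at the optimal rate]\label{alg:boost}\mbox{}\\
\textbf{Input:} Graph $G$.\\
\textbf{Operations:}
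\begin{enumerate}
\item Splitting: apply Lemma~\ref{lem:split} with $p=d/n$ to each pair of vertices independently, obtaining graphs $G_1,\dots,G_m$.
\item Weak recovery: run the algorithm of Theorem~\ref{thm:weak}, with parameters $(d/m,\gamma')$, on an independent uniform relabeling of each $G_j$. Use budget $\eps/m$ for node privacy and $\eps/(2r)$ for edge privacy. Undo the relabeling to get $\hat x^{(j)}$. Subtract its average entry from every coordinate to get $y^{(j)}$.
\item Alignment: let $w_{jl}=\ip{y^{(j)},y^{(l)}}/n$. Let $j_0$ be an index in a pair $j\ne l$ that maximizes $|w_{jl}|$.
\item Voting: return $\hat x=\sign\big(\sum_{l\ne j_0}w_{j_0l}\,y^{(l)}\big)$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Let $m_0$ and $C_0$ be large constants. If $\Lambda\le C_0/\sqrt n$, return uniform signs, whose expected overlap is $\Omega(1/\sqrt n)$. If $\Lambda>C_0/\sqrt n$ and $m<m_0$, Theorem~\ref{thm:weak} gives expected overlap $\Omega(\min\{1,\Lambda\})=\Omega(\Lambda)$. In both cases $\E\err\le\frac12(1-c\Lambda)\le\frac12e^{-c\Lambda}$. Otherwise $m\ge m_0$, and we run Algorithm~\ref{alg:boost}.

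\emph{Privacy.} On adjacent inputs, couple the splitting step on all pairs where the inputs agree. Under node adjacency, each $G_j$ changes only at one vertex. Under edge adjacency, at most $2r$ of the graphs change, each in one edge. Composition gives $\eps$-DP in both cases.

\emph{Utility.} The conditioning in Lemma~\ref{lem:split} removes probability at most $(2p)^{r+1}$ per pair. So, up to total variation distance $n^2(2p)^{r+1}=O(n^{-2})$, the $G_j$ are independent samples from $\SBM_n(d/m,\gamma',x)$. Assume that they are. We have $\gamma'^2d/m\ge2$, and each run has effective budget at least $1$.

Let $\rho_j=\ip{\hat x^{(j)},x}/n$. By Theorem~\ref{thm:weak}, there is a constant $c_1$ such that $|\rho_j|\ge c_1$ with probability at least $0.9$. Except with probability $e^{-m/4}$, this holds for at least half of the runs.

Condition on the number of $+1$ entries of each $\hat x^{(j)}$ in each community, and suppose that this event holds. By the random relabeling, the vectors $\hat x^{(j)}$ are independent and uniformly arranged within the communities. Since $x$ is balanced, $\E y_i^{(j)}=\rho_jx_i+O(n^{-1/3})$. Hoeffding's inequality for sampling without replacement gives
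\[
w_{jl}=\rho_j\rho_l+O(n^{-1/3})\qquad\text{for all }j\ne l,
\]
except with probability $m^2e^{-\Omega(n^{1/3})}=O(n^{-2})$. In that case $|\rho_{j_0}|\ge c_1^2/2$, and
\[
x_i\sum_{l\ne j_0}w_{j_0l}\,y_i^{(l)}=\rho_{j_0}\big(X_i+O(1+mn^{-1/3})\big),\qquad X_i:=\sum_{l=1}^m\rho_lx_iy_i^{(l)}.
\]
The variable $X_i$ is a sum of $m$ independent bounded terms, with mean at least $c_1^2m/2-O(mn^{-1/3})$. So $X_i\ge c_1^2m/4$ except with probability $e^{-\Omega(m)}$. For large $m_0$ and $n$, this implies $\hat x_i=\sign(\rho_{j_0})\,x_i$. Altogether,
\[
\E\err\le2e^{-\Omega(m)}+O(n^{-2})\le\tfrac12e^{-c\Lambda}+O(n^{-2}).\qedhere
\]
\end{proof}

\subsection{Lower bound on the error of private recovery}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $x$ be uniform in $\sbits^n$ and let $\bar e=\E\err(\hat x,x)$. Write $\Ent$ for Shannon entropy and $\Hb$ for the binary entropy function, both in bits. Given $\hat x$, the vector $x$ is determined by the best global sign and the set of errors. Hence
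\begin{equation}\label{eq:entropy}
1+n\Hb(\bar e)\ge\Ent(x\mid\hat x)\ge\sum_i\Ent(x_i\mid\hat x,x_{-i}).
\end{equation}
Fix $i$ and $x_{-i}$, and let $P_\pm$ be the law of $\hat x$ when $x_i=\pm1$. Let $p=d/n$.

\emph{Case $\Lambda=\gamma^2d$.} The Bhattacharyya coefficient between the two laws $\mathrm{Bernoulli}((1\pm\gamma)p)$ is at least $1-2\gamma^2p\ge e^{-4\gamma^2p}$. So the coefficient between the two laws of the graph is at least $e^{-4\Lambda}$, and every test for $x_i$ errs with probability at least $\frac14e^{-8\Lambda}$. Since $\Hb(y)\ge2y$ on $[0,1/2]$, each summand in \eqref{eq:entropy} is at least $\frac12e^{-8\Lambda}$.

\emph{Case $\Lambda=\eps_*<\gamma^2d$.} We claim that for all events $E$,
\begin{equation}\label{eq:label}
P_\pm(E)\le e^{12\Lambda}P_\mp(E)+1/n.
\end{equation}
For node privacy this holds because the two graphs can be coupled to differ only at $i$.

For edge privacy, we have $n^{-3/2}\le\eps<1$. First generate the edges at $i$ with probability $(1-\gamma)p$, and let $P_0$ be the law of the output on this graph. The true graph arises by adding each pair from $i$ to its own community independently, with a probability that is at most $4\gamma p$. The number $Z$ of selected pairs is binomial with mean at most $4\gamma d$, and is independent of the first graph. Let $\delta_1=\delta/(e^\eps-1)$. Each added edge changes $\Pr[\hat x\in E]+\delta_1$ by a factor of at most $e^\eps$. Therefore
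\[
e^{-4\Lambda}\le\E e^{-\eps Z}\le\frac{P_\pm(E)+\delta_1}{P_0(E)+\delta_1}\le\E e^{\eps Z}\le e^{8\Lambda}.
\]
This proves \eqref{eq:label}, since $e^{12\Lambda}\delta_1\le1/n$.

By \cite{KOV15}, a pair satisfying \eqref{eq:label} is a post-processing of the following channel: with probability $1/n$ it reveals $x_i$, and otherwise it reports $x_i$ flipped with probability $1/(1+e^{12\Lambda})$. So each summand in \eqref{eq:entropy} is at least $\Hb(1/(1+e^{12\Lambda}))-1/n$.

\emph{Conclusion.} If $\Lambda\le1/20$, we are in the second case. The bounds $y^2/2\le1-\Hb(\frac{1-y}2)\le y^2$ give $(1-2\bar e)^2\le2(36\Lambda^2+2/n)\le76\Lambda^2$. Thus $\bar e\ge\frac12(1-9\Lambda)$.

If $\Lambda>1/20$, both cases give $2\sqrt{\bar e}\ge\Hb(\bar e)\ge\frac12e^{-12\Lambda}-2/n\ge\frac14e^{-12\Lambda}$. Thus $\bar e\ge e^{-24\Lambda}/64$.

Finally, $x$ is unbalanced with probability at most $2\exp(-n^{1/3}/2)$. This is negligible compared with both $\Lambda\ge n^{-1/2}$ and $e^{-24\Lambda}\ge1/n$. So some balanced $x$ satisfies the claimed bound.
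\end{proof}

\section{Private estimation for mixtures of Gaussians}\label{sec:gmm}

\begin{proof}[Proof of Theorem~\ref{thm:gmm}]
Apply one uniformly random rotation to all samples, and undo it at the end. We may thus assume that $\mu$ is uniform on its sphere. Let $X$ be the $n\times p$ data matrix, let $n'=n+p$, and put
\[
Y=\frac1{\sqrt n}\begin{pmatrix}0&X\\X^\top&0\end{pmatrix}=Z+L_0,\qquad L_0=\lambda(\bar x\bar\mu^\top+\bar\mu\bar x^\top).
\]
Here $\bar x=(x,0)/\sqrt n$ and $\bar\mu=(0,\mu)/\lambda$ are unit vectors, and $Z$ contains the Gaussian noise. Changing one sample changes one row and the corresponding column of $Y$.

We have $\norm Z\to1+\sqrt a$ in probability. Since $\lambda^4>a$, the top eigenvalue of $Y$ converges to $\sqrt{(1+\lambda^2)(a+\lambda^2)}/\lambda>1+\sqrt a$ \cite{BN12}. Fix $\vartheta$ strictly between the two limits. We check that $M_0=\vartheta I-Y$ is w.h.p.\ a witness in dimension $n'$.

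First, $M_0+L_0=\vartheta I-Z\succeq0$, which is (W1).

Next, let $v$ be the top eigenvector of $Y$, with a random sign and norm $\sqrt{n'}$. Its law is invariant under rotations of $\R^p$, and under rotations of $\R^n$ that fix $x$. So $v$ is the sum of a bounded multiple of $(x,0)$ and two vectors with uniformly random directions, in $x^\perp$ and in $\R^p$. Hence $\sum_iv_i^4=O(n')$ w.h.p., and $\norm{v-\clip_Tv}^2=O(n'/T^2)$. Since $\norm{M_0}=O(1)$, the vector $\clip_T(v)/T$ gives (W2) for a large constant $T$ and some constant $g>0$.

Finally, if $u\in[-1,1]^{n'}$ has $q_{M_0}(u)\le-g/2$, then $2\lambda\ip{u,\bar x}\ip{u,\bar\mu}\ge gn'/2$. Both inner products are then at least $g\sqrt{n'}/(4\lambda)$ in absolute value. So $M_0$ is a witness for $(x,0)$ alone, and also for $\sqrt{n'}\bar\mu$ alone.

Use Lemma~\ref{lem:node} with $\cH(N)=\vartheta I-N$ and $B=\vartheta+\lambda$. Taking $S=\emptyset$ shows that $\cD_Y(M_0)=0$. Run the algorithm of Theorem~\ref{thm:mechanism} once, and apply its guarantee to each of the two vectors. Return the first $n$ coordinates of $\hat x$, and the last $p$ coordinates of $z$ scaled to unit length.
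\end{proof}

\appendix
\section{Deferred proofs}\label{sec:deferred}

The first lemma is the standard moment computation behind the semicircle law.

\begin{lemma}[Moments]\label{lem:moments}
Let $W$ be as in Section~\ref{sec:dense}, with $d\to\infty$ and $d=o(n)$. For every fixed $\ell$, the quantity $x^\top W^\ell x/n$ converges in probability to the $\ell$-th moment of the semicircle law on $[-2,2]$. Moreover $\E\sum_i(W^\ell x)_i^4\le C_\ell n$, where $C_\ell$ depends only on $\ell$.
\end{lemma}
\begin{proof}
The entries of $W$ above the diagonal are independent and centered, and $\E|W_{ij}|^m\le2d^{1-m/2}/n$ for $m\ge2$. Consider a connected multigraph with $m$ edges counted with multiplicity, $e$ distinct edges, and $v\le e+1$ vertices. For an embedding into $[n]$, the product of the corresponding entries of $W$ has mean zero unless every multiplicity is at least two. In that case $e\le m/2$, and the absolute moments sum over all embeddings to $O(n^{v-e}d^{e-m/2})$. This is always $O(n)$. It is $o(n)$ unless the multigraph is a tree with every edge doubled.

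Four walks from a common vertex form a connected multigraph. This proves the fourth-moment bound. Two walks have nonzero covariance only if they share an edge and their union has no edge of multiplicity one. The same count then gives $\Var(x^\top W^\ell x)=O(n)$.

In $\E x^\top W^\ell x$, only walks that traverse each edge of a tree twice contribute to first order. Such walks are closed, so the two factors of $x$ cancel. Their number of shapes is the Catalan number of index $\ell/2$ for even $\ell$, and zero for odd $\ell$. Each shape contributes $(1+o(1))n$, because $\E W_{ij}^2=O(1/n)$ and $\sum_j\E W_{ij}^2=1+o(1)$ uniformly in $i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Let $p_\pm=(1\pm\gamma)p$. On input $1$ or $0$, sample respectively from
\[
K_1=\frac{(1-p_-)Q_+-(1-p_+)Q_-}{p_+-p_-}\qquad\text{or}\qquad K_0=\frac{p_+Q_--p_-Q_+}{p_+-p_-}.
\]
Both have total mass one, and $p_\pm K_1+(1-p_\pm)K_0=Q_\pm$. They are nonnegative provided that $1-2\gamma p\le Q_+/Q_-\le e^\gamma$ pointwise, because $(1-p_+)/(1-p_-)\le1-2\gamma p$ and $p_-e^\gamma\le p_+$.

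Let $q_\pm=(1\pm\gamma')p/m\le1/8$ and $o_\pm=q_\pm/(1-q_\pm)$. A string with $j\le r$ ones has probability $o_\pm^j/Z_\pm$ under $Q_\pm$, where $Z_\pm=\sum_{j\le r}\binom mjo_\pm^j$ and $1\le Z_-\le Z_+$. Since
\[
\log\frac{o_+}{o_-}\le\frac{q_+-q_-}{q_-(1-q_+)}\le4\gamma',
\]
we have $Q_+/Q_-\le e^{4r\gamma'}=e^\gamma$. For the other direction,
\[
Z_+-Z_-\le(1-q_+)^{-m}-(1-q_-)^{-m}\le m(q_+-q_-)(1-q_+)^{-m-1}\le4\gamma'p.
\]
Hence $Q_+/Q_-\ge Z_-/Z_+\ge1-4\gamma'p\ge1-2\gamma p$.
\end{proof}

\end{document}
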